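\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}\newcommand{\Q}{\mathbf Q}
\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}\newcommand{\MM}{\mathcal M}
\newcommand{\pp}{\mathfrak p}\newcommand{\dd}{\mathfrak d}\newcommand{\mm}{\mathfrak m}
\newcommand{\SSS}{\mathfrak S}\newcommand{\pr}{\mathbf 1_{\mathcal P}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[A complete bias for primes in number fields]{A complete bias for primes in number fields\\ of degree at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
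Following a question of Fouvry, Devin conjectured that the absolute value of the odd coordinate of a Gaussian prime is more often $1$ than $3$ modulo $4$. We prove an analogue in every number field of degree $n\ge3$, assuming only the Generalized Riemann Hypothesis. The bias has size $x^{1-1/n}/\log x$ and holds for all large $x$. The proof rests on an unconditional asymptotic formula for prime elements on an affine hyperplane. The quadratic case remains open.
\end{abstract}
\maketitle

\section{Introduction}

Write each prime $p\equiv1\bmod4$ as $a^2+4b^2$. By Hecke's equidistribution theorem, $|a|$ is $1$ or $3$ modulo $4$ with equal frequency. Let $D_2(x)$ be the excess of the first class over the second among the primes below $x$. Devin \cite[Conj.~1.2]{Dev} conjectured a \emph{complete bias}: $D_2(x)\ge0$ on a set of logarithmic density one. Under the Generalized Riemann Hypothesis (GRH), she obtained limiting distributions for the races given by functions of the angle with Fourier coefficients $O(|m|^{-1-\epsilon})$. The function defining $D_2$ jumps across the line $a=0$, so it is not covered. This raises two questions:
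\begin{enumerate}
\item can one prove a bias for a race that has such a jump?
\item what determines the size of the bias?
\end{enumerate}

We answer both in all number fields of degree at least three. Here is the first example. Let $\theta=\sqrt[3]2$. The ring $\Z[\theta]$ is principal, with fundamental unit $\varepsilon=1+\theta+\theta^2$. So each ideal of prime norm $p$ has exactly one generator satisfying
\[p=a^3+2b^3+4c^3-6abc,\qquad p^{1/3}\le a+b\theta+c\theta^2<\varepsilon p^{1/3}.\]
Let $D(x)$ be the number of these triples $(a,b,c)$ with $p\le x$ and $|c|\equiv1\bmod4$, minus the number with $p\le x$ and $|c|\equiv3\bmod4$.

\begin{theo}\label{th cubic}
Assume GRH for the Hecke $L$-functions of $\Q(\theta)$. There is a constant $C>0$ such that $D(x)\sim Cx^{2/3}/\log x$. In particular $D(x)>0$ for all large $x$.
\end{theo}

No hypothesis is needed on linear independence of zeros, on their multiplicities, or on central values. The bias exceeds Chebyshev's scale $\sqrt x/\log x$ by a power of $x$. It comes from the planes $c=\pm1,\pm3,\dots$ near the jump, and most of the work lies in counting primes on each of them. This part is unconditional. The plane $c=1$ gives a cubic analogue of Landau's problem on primes $1+4b^2$.

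\begin{theo}\label{th Landau}
The polynomial $a^3+2b^3-6ab+4$ takes infinitely many prime values.
\end{theo}

We do not prove Devin's conjecture for $\Z[i]$ itself. Both halves of our argument fail in degree two.

In Section~\ref{sec setting} we state the general results, Theorems~\ref{th bias} and~\ref{th plane}, and deduce the two theorems above. Section~\ref{sec Hecke} derives the general results from Proposition~\ref{prop main}. Section~\ref{sec heuristic} is a heuristic discussion of the Gaussian case. Sections~\ref{sec bilinear} and~\ref{sec proof} prove Proposition~\ref{prop main}.

\section{Chebyshev's bias across a hyperplane}\label{sec setting}

\subsection{Motivations and setting}

Rubinstein and Sarnak \cite{RS} described prime races that involve finitely many $L$-functions, assuming GRH and linear independence. Sarnak \cite{Sar} observed that a race with a jump involves infinitely many, and Devin \cite{Dev} treated absolutely convergent combinations. Permanent biases are known in other settings. Fiorilli and Jouve \cite{FJ} found them in Chebotarev races where the zeros cancel. Dunn and Radziwi\l\l{} \cite{DR} proved under GRH the bias of size $x^{5/6}/\log x$ in cubic Gauss sums.

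Primes on hyperplanes \emph{through the origin} were counted by Heath-Brown \cite{HB} and Heath-Brown--Moroz \cite{HBM} in degree $3$, and by Maynard \cite{May} in degree $n\ge4$, who also allows higher codimension. These works concern homogeneous norm forms, possibly with congruence conditions. We need the parallel hyperplanes that miss the origin.

Fix a number field $K$ of degree $n\ge3$, with ring of integers $\OO$, different $\mathfrak D$ and norm $N$. Let $r_K$ be the residue of $\zeta_K$ at $1$. Put $K_\R=K\otimes\R=\prod_{v\mid\infty}K_v$, $G=K_\R^\times$ and $\|x\|=\max_v|x_v|$. A \emph{prime element} is a generator of a non-zero prime ideal. A function on ideals is evaluated at an element $\alpha$ through $(\alpha)$, and $\pr$ is the indicator function of the prime ideals. We write $e(t)=e^{2\pi it}$, $\LL=\log X$, $\LL_2=\log\log X$, and $c_q$ for the Ramanujan sum.

Fix a surjective linear form $\ell:\OO\to\Z$. Then $\ell(x)=\operatorname{Tr}(\delta x)$, where $\mathfrak b=\delta\mathfrak D$ is an integral ideal divisible by no rational prime. For $(r,q)=1$, the mean of $e(r\ell(\alpha)/q)$ over $(\OO/q)^\times$ is
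\[g(q)=\mu(\mathfrak q)/\phi(\mathfrak q),\qquad \mathfrak q=q\OO/\gcd(q\OO,\mathfrak b).\]
The function $g$ is multiplicative and supported on squarefree integers, and $g(q)\ll q^{-5/2}$. For an integer $a$ and a Dirichlet character $\chi$, set
\[\SSS(a)=\sum_{q\ge1}g(q)c_q(a),\qquad \SSS_\chi=\prod_p\bigl(1+(p\chi(p)-1)g(p)\bigr).\]

\begin{defi}
A bounded set $\BB\subset G$ is \emph{admissible} if it is defined by finitely many inequalities $m_j(x)\le c_j$, and possibly by sign conditions at real places. Here $c_j>0$, and each $m_j$ is a non-constant monomial in the $|x_v|$ with exponents in $\Z$. We write $\mathfrak v$ for the measure of $\BB\cap\ker\ell$, normalized so that $\OO\cap\ker\ell$ has covolume $1$.
\end{defi}

For example, $\{\|x\|\le1\}$ is admissible and has $\mathfrak v>0$. Fix an admissible $\BB$. Let $\Pi(X;a)$ be the number of prime elements $\pi\in X\BB$ with $\ell(\pi)=a$. Implied constants may depend on all the fixed data.

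\subsection{Statement of the main results}

\begin{theo}\label{th bias}
Let $\chi$ be an odd Dirichlet character modulo $k$. Assume the Riemann Hypothesis for the unitary Hecke characters of $K$ of modulus $k\OO$. Then, summing over prime elements,
\[\sum_{\pi\in X\BB}\chi(|\ell(\pi)|)=2L(0,\chi)\,\SSS_\chi\,\frac{\mathfrak v}{nr_K}\frac{X^{n-1}}{\log X}+O\Bigl(\frac{X^{n-1}}{(\log X)^{5/4}}\Bigr).\]
\end{theo}

\begin{theo}\label{th plane}
Fix $B\ge1$. Unconditionally, for $0<|a|\le(\log X)^B$,
\[\Pi(X;a)=\SSS(a)\frac{\mathfrak v}{nr_K}\frac{X^{n-1}}{\log X}+O\Bigl(\frac{X^{n-1}}{(\log X)^{3/2}}\Bigr).\]
\end{theo}

\subsection{The direction of the bias}

For the odd character $\chi_4$ modulo $4$, we have $2L(0,\chi_4)=1$. Since $-(p-1)^{-1}\le g(p)\le(p-1)^{-2}$, every factor of $\SSS_{\chi_4}$ is non-negative. So the main term never favours $3\bmod4$.

Suppose that $\OO=\Z[\theta]$ and that $\ell$ is the coefficient of $\theta^{n-1}$. Then $\mathfrak b=\OO$, so $|g(p)|\le(p-1)^{-n}$. Also $g(2)\ne1$, because $2$ cannot split completely in a monogenic ring of rank at least $3$. Hence $\SSS_{\chi_4}>0$ and $\SSS(1)>0$.

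\begin{proof}[Proofs of Theorems~\ref{th cubic} and~\ref{th Landau}]
Take $\theta=\sqrt[3]2$, this form $\ell$, $X=x^{1/3}$ and
\[\BB=\{(x_1,x_2)\in\R^\times\times\mathbf C^\times:\ x_1>0,\ x_1|x_2|^2\le1,\ 1\le x_1^2/|x_2|^2\le\varepsilon^3\}.\]
The point $(1+\theta/10)/2$ of $\ker\ell$ is interior to $\BB$, so $\mathfrak v>0$. Prime ideals of degree greater than one contribute $O(\sqrt x)$. Apply Theorem~\ref{th bias} with $\chi=\chi_4$, and Theorem~\ref{th plane} with $a=1$.
\end{proof}

\subsection{The technical statement}

Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a large constant $B$, put $\eta=\LL^{-B}$. On the components of $G$ allowed by the sign conditions, define
\[W(x)=\vartheta\bigl(\log(|Nx|/\eta)\bigr)\prod_j\vartheta\bigl(\eta^{-1}\log(c_j/m_j(x))\bigr),\]
and set $W=0$ elsewhere. On the support of $W$ we have $\eta\ll|x_v|\ll1$. Its derivatives of order $i$ are $O(\eta^{-2i})$.

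\begin{lem}\label{lem smooth}
There is $\delta_0>0$, independent of $B$, such that $\int_{\ker\ell}W=\mathfrak v+O(\eta^{\delta_0})$ and
\[\sum_{\alpha\in\OO,\ \ell(\alpha)=a}|\mathbf 1_\BB-W|(\alpha/X)\ll\eta^{\delta_0}X^{n-1}\qquad(|a|\le\LL^B).\]
\end{lem}

\begin{proof}
Where $W\ne\mathbf 1_\BB$, one of finitely many fixed polynomials is $O(\eta)$: either $Nx$, or the numerator of some $m_j(x)^2-c_j^2$. The form $\ell$ is a combination of all $n\ge3$ embeddings with non-zero coefficients. So the restrictions of the embeddings to $\ker\ell$ are non-zero and pairwise non-proportional. By unique factorization, none of our polynomials vanishes identically on $\ker\ell$. Translate $\alpha$ into $\ker\ell$ by a vector of size $O(|a|)$. Then use the one-variable sublevel bound along a lattice direction in which the leading form does not vanish.
\end{proof}

\begin{prop}\label{prop main}
Let $B$ be a sufficiently large constant. For large $X$ there exist a bounded function $E\ge0$ on ideals and a number
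$\mathcal N=\frac{\mathfrak v}{nr_K}X^{n-1}\LL^{-1}+O(X^{n-1}\LL^{-3/2})$ such that
\begin{equation}\label{eq main}
\sum_{\ell(\alpha)=a}(\pr-E)(\alpha)W(\alpha/X)=\SSS(a)\mathcal N+O(X^{n-1}\LL^{-B})\qquad(0<|a|\le\LL^B).
\end{equation}
If $n\ge4$, then $E=0$. If $n=3$, then $E=\frac13s*s*s$, where $s(\mathfrak n)=\pr(\mathfrak n)\varpi(\log N\mathfrak n)$. Here $\varpi$ is smooth, has bounded derivatives, and is supported in $\LL+O(\LL_2)$. In this case
\begin{equation}\label{eq sieve}
\sum_{\ell(\alpha)=a}E(\alpha)W(\alpha/X)\ll X^2\LL^{-2}\LL_2^4\qquad\text{for all }a\ne0.
\end{equation}
\end{prop}

Theorem~\ref{th plane} follows at once from Lemma~\ref{lem smooth} and this proposition.

\section{$L$-functions of Hecke characters on $K$}\label{sec Hecke}

\subsection{From elements to characters}

Fix an integral ideal $\mathfrak c$ in each ideal class. For each non-zero integral ideal $\dd$, use the unit theorem to choose $u_\dd$ with
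\begin{equation}\label{eq gen}
(u_\dd)=\mathfrak c\dd,\qquad |(u_\dd)_v|\asymp N\dd^{1/n}\quad\text{for all }v.
\end{equation}

For a unitary character $\xi$ of $G$, let $|\xi|$ be the norm of its differential. Define $\tau(\xi)$ by $\xi(t)=t^{i\tau(\xi)}$ for scalars $t>0$, and put $\widehat F(\xi)=\int_GF\bar\xi\,d^\times x$.

For a character $\psi$ of $(\OO/q)^\times$, let $\Omega_\psi$ be the set of unitary Hecke characters $\omega$ such that $\omega((\alpha))=\psi(\alpha)\xi_\omega(\alpha)$ for some $\xi_\omega\in\widehat G$. It is a coset of the group of unramified characters, and we give it a suitably normalized Haar measure. The image of this measure in $\widehat G$ has bounded mass on unit cubes. Poisson summation over $\OO^\times$ and orthogonality on the class group give
\begin{equation}\label{eq Poisson}
\sum_{\alpha\in K^\times}f(\alpha)\psi(\alpha)F(\alpha)=\int_{\Omega_\psi}\widehat F(\xi_\omega)\sum_{\mathfrak n}f(\mathfrak n)\omega(\mathfrak n)\,d\omega .
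\end{equation}
Here $F\in C_c^\infty(G)$, and $f$ is finitely supported on fractional ideals prime to $q$.

If $\psi$ is non-trivial, then $L(s,\omega)$ has no pole. For fixed $q$, the Riemann Hypothesis and the explicit formula \cite[Chap.~5]{IK} then give, for $y\ge2$,
\begin{align}
\sum_{N\pp\le y}\omega(\pp)N\pp^{-1/2}&\ll(\log y)^3\log(2+|\xi_\omega|),\label{eq RH1}\\
\sum_\pp\varpi_0(\log(N\pp/y))\,\omega(\pp)N\pp^{-1/2}&\ll1+\frac{\log(2+|\xi_\omega|)}{\log y}.\label{eq RH2}
\end{align}
In \eqref{eq RH2}, $\varpi_0$ is smooth, supported in $[-1,1]$, and has bounded derivatives.

We also use two unconditional results of Mitsui \cite{Mit} (see also \cite{Kai}), valid for any fixed $J$.
\begin{enumerate}
\item[(M1)] If $\psi$ is non-trivial and $q,|\xi_\omega|\le(\log y)^J$, then $\sum_{N\pp\le y}\omega(\pp)\ll y(\log y)^{-J}$.
\item[(M2)] For a cube $\mathcal C\subset\{\|x\|\ll X\}$, one has $\sum_{\pi\in\mathcal C}\log|N\pi|=r_K^{-1}\operatorname{vol}\mathcal C+O(X^n\LL^{-J})$. The volume is normalized so that $\OO$ has covolume $1$.
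\end{enumerate}

\subsection{Primes far from the hyperplane}

Fix $\Phi\in C_c^\infty(G)$ whose translates $\Phi(x/y)$ under a cocompact lattice of $G$ sum to $1$.

\begin{lem}\label{lem Tate}
Let $h$ be a fixed function on $\R$ whose Fourier transform lies in $C_c^\infty(\R\smallsetminus\{0\})$. Let $1\le A\le X$, $M=X/A$ and $\|y\|\ll X$. Then $F(x)=h(\ell(x)/A)|Nx|^{1/2}\Phi(x/y)$ satisfies
\[\widehat F(\xi)\ll A^{n/2}(1+|\tau(\xi)|)^{-2}(1+|\xi|/M)^{-2n}.\]
The same holds for any fixed smooth $h$ if $A\asymp X$.
\end{lem}

\begin{proof}
The last assertion follows by integration by parts. For the first, write $h(t)=\int\hat h(s)e(st)\,ds$. All invariant derivatives of the phase $s\ell(x)/A$ are $O(M)$. So if $|\xi|$ exceeds a large multiple of $M$, integration by parts gives $\widehat F(\xi)\ll_JX^{n/2}|\xi|^{-J}$, which suffices.

For the other $\xi$, put $f(x)=\Phi(x/y)\bar\xi(x)|Nx|^{-1/2}$ and $\tilde f(w)=\int f(x)e(\ell(wx))\,dx$. The gamma factors in the local functional equations \cite{Tate} have constant modulus on the central line. Therefore
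\[|Nw|^{1/2}\tilde f(w)=\int_{\widehat G}b(\xi')\xi'(w)\,d\xi',\qquad |b(\xi')|\ll|\widehat\Phi(\xi/\xi')|.\]
Up to a constant, $\widehat F(\xi)=\int\hat h(s)\tilde f(s/A)\,ds$. Since $\int\hat h(s)|s|^{-n/2}\xi'(s)\,ds\ll(1+|\tau(\xi')|)^{-2}$, the bound follows.
\end{proof}

\begin{prop}\label{prop far}
Assume the hypothesis of Theorem~\ref{th bias}. Let $\psi$ be a non-trivial character of $(\OO/k)^\times$, and let $h$, $A$ be as in Lemma~\ref{lem Tate}. Then
\begin{equation}\label{eq far}
\sum_{\pi\in X\BB}\psi(\pi)h(\ell(\pi)/A)\ll X^{n-1}A^{1-n/2}\LL^{O(1)}.
\end{equation}
If $n=3$ and $A\le X^{1/10}$, then also
\begin{equation}\label{eq farE}
\sum_\alpha E(\alpha)W(\alpha/X)\psi(\alpha)h(\ell(\alpha)/A)\ll X^2A^{-1/2}\LL^{-1}\LL_2^{O(1)}.
\end{equation}
\end{prop}

\begin{proof}
Call a \emph{$T$-window} the indicator of an interval of length at most $T$, smoothed at scale $1/T$. Its Fourier transform is $O(\min(T,|t|^{-1},Tt^{-2}))$. Hence a bounded product of sign conditions and $T$-windows in logarithms of monomials has the form
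\begin{equation}\label{eq window}
\int\xi_0(x)\,d\nu(\xi_0),\qquad\int\log(2+|\xi_0|)\,d|\nu|\ll(\log T)^{O(1)}.
\end{equation}

For non-zero $\alpha\in\OO$ with $\|\alpha\|\ll X$, the numbers $m_j(\alpha)^2$ are algebraic, of bounded degree and height $X^{O(1)}$. By Liouville's inequality, distinct values have logarithms at least $X^{-O(1)}$ apart. So on these $\alpha$, the function $\mathbf 1_{X\BB}$ agrees \emph{exactly} with a function \eqref{eq window} with $T=X^{O(1)}$. Only $O(\LL^n)$ translates of $\Phi$ are needed to cover these $\alpha$.

For each translate and each $\xi_0$, apply \eqref{eq Poisson} to $F\xi_0$, with $f(\pp)=N\pp^{-1/2}$ on primes of norm $O(X^n)$. The majorant in Lemma~\ref{lem Tate} has integral $O(A^{n/2}M^{n-1})$, and $A^{n/2}M^{n-1}=X^{n-1}A^{1-n/2}$. So \eqref{eq RH1} gives \eqref{eq far}.

For \eqref{eq farE}, only $O(\LL_2^3)$ translates are needed. On them, $W(x/X)$ has the form \eqref{eq window} with $T=\LL^{O(1)}$. The inner sum in \eqref{eq Poisson} is now $\frac13Q(\omega)^3$, where $Q(\omega)=\sum s(\pp)\omega(\pp)N\pp^{-1/2}$. By \eqref{eq RH2},
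\[Q(\omega)\ll\LL_2\bigl(1+\LL^{-1}\log(2+|\xi_\omega|)\bigr).\]
So it suffices to prove, for every translate $\mathcal R$ of $\{|\xi|\le M,\ |\tau(\xi)|\le1\}$, that
\begin{equation}\label{eq mean}
\int_{\xi_\omega\in\mathcal R}|Q(\omega)|^2\,d\omega\ll M^2\LL_2/\LL .
\end{equation}
Majorize $\mathbf 1_{\mathcal R}$ by some $\widehat F_1\ge0$, where $F_1\ll M^2$ is supported within $O(1/M)$ of the scalars in $[\frac12,2]$. By \eqref{eq Poisson}, the integral is $\ll M^2\sum(N\pp N\pp')^{-1/2}$. The sum is over $\pp,\pp'$ in the support of $s$, and $\alpha$ in the support of $F_1$ with $(\alpha)=\pp/\pp'$.

The lattice points $u_{\pp'}$ and $\alpha u_{\pp'}$ have size $O(X^{0.34})$ and make an angle $O(1/M)$. Their exterior product is $o(1)$, hence zero, so $\alpha\in\Q$. Thus either $\alpha=1$ and $\pp=\pp'$, or both primes are inert. The first case contributes $O(M^2\LL_2/\LL)$, and the second $O(M^2X^{-1/4})$. This proves \eqref{eq mean}.
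\end{proof}

\subsection{Proof of Theorem~\ref{th bias} as a consequence of Proposition~\ref{prop main}}

Fix an even smooth $\varphi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $S=\sgn*\hat\varphi$, $S_0=\sgn-S$ and $h(t)=S(t)-S(t/2)$. Then $h$ is as in Lemma~\ref{lem Tate}. The function $S_0$ is odd and decays rapidly, and $S_0(0^+)=1$.

We have $\chi(|a|)=\chi(a)\sgn a$. On $(\OO/k)^\times$, the function $\chi\circ\ell$ is a combination of characters $\psi$ that restrict to $\chi$ on $\Z$. These are all non-trivial.

Let $A_0$ be a power of $2$ close to a large power of $\LL$. Let $A'$ be the least power of $2$ exceeding $X$. Summing over powers of $2$,
\[\sgn a=S_0(a/A_0)+\sum_{A_0\le A<A'}h(a/A)+S(a/A').\]
By \eqref{eq far}, the sum in Theorem~\ref{th bias} equals
\[\sum_{0<|a|\le A_0\LL}\chi(a)S_0(a/A_0)\Pi(X;a)+O(X^{n-1}\LL^{-2}).\]
Now choose $B$ large, and apply Lemma~\ref{lem smooth} and \eqref{eq main}. With the same error, the sum becomes
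\begin{equation}\label{eq two}
\mathcal N\sum_{a\ne0}\chi(a)S_0(a/A_0)\SSS(a)+\sum_\alpha E(\alpha)W(\alpha/X)\chi(\ell(\alpha))S_0(\ell(\alpha)/A_0).
\end{equation}

The second sum occurs only when $n=3$. Take a power of two $A_1\asymp\LL^{2/3}$, and write
\[S_0(a/A_0)=S_0(a/A_1)+\sum_{A_1\le A<A_0}h(a/A).\]
Use \eqref{eq sieve} for the first term and \eqref{eq farE} for the others. The total is $O(X^2\LL^{-4/3}\LL_2^{O(1)})$.

For the first sum, write $\SSS(a)=\sum_{d\mid a}\lambda(d)$, where $\lambda(d)=d\sum_m\mu(m)g(dm)\ll d^{-3/2}$. By Mellin inversion, moving the contour to real part $-\frac14$,
\[\sum_{b\ge1}\chi(b)S_0(bd/A_0)=L(0,\chi)+O\bigl((d/A_0)^{1/4}\bigr).\]
Since $\sum_d\lambda(d)\chi(d)=\SSS_\chi$, the sum over $a$ in \eqref{eq two} is $2L(0,\chi)\SSS_\chi+O(A_0^{-1/4})$. This proves the theorem. \qed

\section{Heuristic for the Gaussian case}\label{sec heuristic}

This section contains no proofs and is not used elsewhere. When $n=2$, the bound \eqref{eq far} no longer decays with $A$, and Theorem~\ref{th plane} would solve Landau's problem. The formula of Theorem~\ref{th bias} is still informative.

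For $K=\Q(i)$ and $\ell=\operatorname{Re}$, one finds $\SSS_{\chi_4}=\prod_{p>2}(1-1/p)^{-1}$. This divergence corresponds to the infinite mean value found in \cite[\S5]{Dev}. Truncating $\sum_d\lambda(d)\chi_4(d)$ at $d=X=\sqrt x$ replaces it by $\frac12\log X$. We have $\mathfrak v=2$ and $r_K=\pi/4$, and four prime elements above each $p$ have odd real part. This suggests
\[D_2(x)\sim\frac{\sqrt x}{2\pi}.\]
Truncating Devin's sum over central zeros at frequency $\sqrt x$ gives the same constant.

\section{Bilinear forms on the quadric $u\cdot v=a$}\label{sec bilinear}

Let $P=\LL^C$ for a fixed $C\ge1$, and let $0<|a|\le P$. Implied constants may depend on $C$. For $Y>4P^2$, define
\[\MM_Y(b)=\sum_{q\le P}c_q(b-a)\int_\R\varphi(Yz)e(z(b-a))\,dz,\qquad\KK_Y(b)=\mathbf 1_{b=a}-\MM_Y(b).\]
Thus $\KK_Y(b)=\int_0^1\mm(t)e(t(b-a))\,dt$, where $\mm$ is even and $0\le\mm\le1$. The function $\mm$ vanishes within $1/Y$ of the fractions of denominator at most $P$. It equals $1$ at distance more than $2/Y$ from them.

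Below, $u,v\in\Z^n$. We fix an even Schwartz function $w\ge0$ on $\R^n$, with $w\ge1$ on the unit ball and $\hat w$ supported inside that ball.

\begin{prop}\label{prop II}
There is $c=c(n)>0$ with the following property. Let $U\le V$ and $UV\asymp X$. Assume $U\ge X^{1/3}P$ if $n=3$, and $U\ge X^{2/7}$ if $n\ge4$. Then for $|\beta_u|,|\gamma_v|\le1$,
\[\sum_{U/2<|u|\le U}\ \sum_{|v|\le V}\beta_u\gamma_v\KK_{X/P}(u\cdot v)\ll|a|\LL P^{-c}X^{n-1}.\]
\end{prop}

As in \cite{HB,May}, we apply Cauchy's inequality and count the vectors $v$ attached to two vectors $u,u'$. We do this only when $U^2$ is at most about $V$. The general case is reduced to this one by cutting the $u$ into narrow cones and using the $GL_n(\Z)$-invariance of $u\cdot v$.

\subsection{Small denominators}

The first lemma combines the double large sieve \cite{BI} with Kloosterman's idea of averaging over numerators.

\begin{lem}\label{lem major}
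Let $\beta$ and $\gamma$ be supported on $|u|\le U$ and $|v|\le V$, where $U,V\ge1$. With $Q=q(1+UV|z|)$,
\[\sum_{u,v}\beta_u\gamma_vc_q(u\cdot v-a)e(zu\cdot v)\ll|aq|^{1/2}\Bigl(Q+U+V+\frac{UV}Q\Bigr)^{n/2}\|\beta\|_2\|\gamma\|_2 .\]
\end{lem}

\begin{proof}
Consider the matrix $(c_q(i\cdot j-a))$ on $(\Z/q)^n$. It is the Fourier transform, of norm $q^{n/2}$, followed by $\sum_r^*e(-ar/q)\rho(r)$, where $\rho(r)$ is dilation by $r$. Since $\rho$ is a unitary representation of $(\Z/q)^\times$, the second operator has norm at most $\max_\psi|\sum_r^*\psi(r)e(-ar/q)|\le|aq|^{1/2}$.

Put $y=|z|+1/(UV)$, and
\[F_j(t)=w\Bigl(\frac t{yU}\Bigr)\sum_{v\equiv j\,(q)}\gamma_ve(t\cdot v),\qquad H_i=\sum_jc_q(i\cdot j-a)F_j.\]
The square of our sum is at most $\|\beta\|_2^2\sum_i\sum_{u\equiv i,\,|u|\le U}|H_i(zu)|^2$. Each $H_i$ has spectrum in the ball of radius $2V$. A cube of side $1/V$ contains $O((1+U/Q)^n)$ of the points $zu$ with $u\equiv i$. By the Plancherel--P\'olya inequality, the double sum is
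\[\ll(1+U/Q)^nV^n\sum_i\|H_i\|_2^2\le(1+U/Q)^nV^n|a|q^{n+1}\sum_j\|F_j\|_2^2 .\]
Finally $\sum_j\|F_j\|_2^2\ll(yU)^n(1+V/Q)^n\|\gamma\|_2^2$, and $qyUV=Q$.
\end{proof}

\subsection{The unbalanced case}

\begin{lem}\label{lem unbalanced}
Let $U\ge X^{1/10}$, $UX^{1/10}\le V\le X$ and $UV\LL^{-O(1)}\le Y\le UVP^{-1/4}$. Assume $U^2\le V$ if $n\ge4$, and $U^2\le V\LL^{O(1)}$ if $n=3$. Then for $|\beta_u|\le1$,
\[\sum_{|v|\le V}\Bigl|\sum_{0<|u|\le U}\beta_u\KK_Y(u\cdot v)\Bigr|^2\ll\LL(UV)^{n-1}+|a|\LL P^{-1/4}U^{2n-2}V^{n-2}.\]
\end{lem}

\begin{proof}
The left side is at most $\sum_{u,u'}\beta_u\bar\beta_{u'}\mathcal G(u,u')$, where
\[\mathcal G(u,u')=\sum_vw(v/V)\KK_Y(u\cdot v)\KK_Y(u'\cdot v).\]

\emph{Step 1: parallel pairs.} Let $u,u'$ be multiples of a primitive vector $u^*$. The lattice orthogonal to $u^*$ has covolume $|u^*|$ and is generated by vectors of length $O(V)$. Since $\sum_b\KK_Y(b)^2\le1$, Cauchy's inequality gives $\mathcal G\ll V^{n-1}/|u^*|$. These pairs contribute
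\[\ll\sum_{|u^*|\le U}U^2V^{n-1}|u^*|^{-3}\ll\LL(UV)^{n-1}.\]

For the other pairs, put $\Delta=|u\wedge u'|$, so that $1\le\Delta\le U^2$. Poisson summation gives
\begin{equation}\label{eq G}
\mathcal G(u,u')=\sum_{m\in\Z^n/(\Z u+\Z u')}\iint_{\R^2}\mm(t)\mm(t')e(-a(t+t'))V^n\hat w\bigl(V(tu+t'u'-m)\bigr)\,d t\,dt'.
\end{equation}

\emph{Step 2: terms with $m$ in the plane of $u$ and $u'$.} These are indexed by the group
\[\Gamma=\{(s,s')\in(\Q/\Z)^2:su+s'u'\in\Z^n\},\]
whose order is at most $\Delta$. Each term is $O(V^{n-2}/\Delta)$. In it, $|t-s|$ and $|t'-s'|$ are at most $U/(V\Delta)$.

Let $\mathcal C\subset(\Q/\Z)^2$ be cyclic of order $q$. There are $q\prod_{p\mid q}(1+1/p)$ such subgroups. We claim that
\begin{equation}\label{eq count}
\#\{(u,u'):\ 0<\Delta\le\Delta_0,\ \mathcal C\subset\Gamma\}\ll U^2\Delta_0^{n-1}q^{-n}.
\end{equation}
Indeed, the $n$ columns $(u_i,u_i')$ lie in a sublattice of $\Z^2$ of index $q$. A symmetric convex set that contains two independent vectors of this lattice contains $O(\text{area}/q)$ of its points. So the longest column can be chosen in $O(U^2/q)$ ways. The others then lie in a symmetric convex set of area $O(\Delta_0)$. This proves \eqref{eq count}.

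Suppose first that $\Delta<U^2P^{-1/4}$. We have $|\Gamma|=\sum_{\mathcal C\subset\Gamma}\phi(|\mathcal C|)$. So the pairs with $\Delta\asymp\Delta_0$ contribute
\[\ll V^{n-2}U^2\Delta_0^{n-2}\sum_{q\le U^2}q^{2-n},\]
which is acceptable after summing over dyadic $\Delta_0$.

Suppose next that $\Delta\ge U^2P^{-1/4}$. Then $|t-s|\le1/Y$. If the denominator of $s$ is at most $P$, then $\mm(t)=0$. Otherwise $\mm(t)=1$, because $1/(PU^2)>3/Y$. The same holds for $t'$. Group the remaining $(s,s')$ according to the cyclic subgroup they generate. A subgroup generated by $(r,r')/q$ has order $q>P$, and it contributes $c_q(a(r+r'))$ times an integral of size $O(V^{n-2}/\Delta)$. For $d\mid q$, the proportion of subgroups with $d\mid r+r'$ is at most $1/d$. Hence $\sum_{\mathcal C}|c_q(a(r+r'))|\ll|a|q^{3/2}$. By \eqref{eq count}, the total is
\[\ll|a|P^{1/4}U^{2n-2}V^{n-2}\sum_{q>P}q^{3/2-n},\]
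which is acceptable.

\emph{Step 3: terms with $m$ outside the plane.} Such an $m$ is at distance at least $1/\Delta$ from the plane. So these terms occur only when $\Delta>V$, and the proof is complete for $n\ge4$.

Let $n=3$. It suffices to show that these terms contribute $\ll U^6\LL^{O(1)}\exp(-\LL^{1/3})$. Use a smooth partition of unity in $(u\wedge u')/V$ and permute coordinates. We may then assume that $d=u_1u_2'-u_2u_1'$ satisfies $|d|>V/2$.

Fix $u_1,u_2,u_1',u_2'$. Let $\Lambda\subset\Z^2$ be the lattice of index $|d|$ generated by $(u_1,u_1')$ and $(u_2,u_2')$, and put $y=(u_3,u_3')$. Write
\[m=su+s'u'+(0,0,h/d),\qquad h=\det(u,u',m).\]
Then $0<|h|\le\Delta/V\le\LL^{O(1)}$.

In these terms $\mm(t)=\mm(t')=1$. To see this, suppose that $|t-r/q|\le2/Y$ with $q\le P$. The point $m-ru/q$ lies in $q^{-1}\Z^3$ and off the line $\R u'$, so its distance from that line is at least $1/(PU)$. But this distance is at most $1/V+2U/Y\le\LL^{O(1)}/V$, a contradiction.

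So the terms with a given $h$ add up to $J(y)\kappa(y)$, where
\begin{align*}
J(y)&=\iint e(-a(z+z'))V^3\hat w\bigl(V(zu+z'u'-(0,0,h/d))\bigr)\,dz\,dz',\\
\kappa(y)&=\sum_{\psi:\ \psi(y)=e(-h/d)}\bar\psi(a,a),
\end{align*}
and $\psi$ runs over the characters of $\Z^2/\Lambda$. In $J$, the first two coordinates confine $(z,z')$ to a set of area $O(V^{-2}/|d|)$ on which $z,z'\ll U/(V|d|)$. Hence $J$ and the partition of unity have derivatives $\LL^{O(1)}$ in $y/U$. By Fourier series we can separate the variables $u_3,u_3'$ in them, at a cost of $\LL^{O(1)}$.

If $y$ has order $o$ in $\Z^2/\Lambda$, the sum $\kappa(y)$ is empty unless $d\mid oh$, and then it has $|d|/o$ terms. Thus $|\kappa|\le|h|$.

Call $(u_1,u_2,u_1',u_2')$ \emph{regular} if there is a prime $p>\exp(\LL^{1/2})$, with $p\,\|\,d$, that divides none of the vectors
\[(u_1,u_2),\qquad(u_1',u_2'),\qquad(u_1-u_1',u_2-u_2').\]
These vectors are non-zero, and each $d\ne0$ arises from $O(U^2\LL)$ quadruples. By the standard bound for smooth numbers, the irregular quadruples therefore number $O(U^4\exp(-\LL^{1/3}))$. We bound their contribution trivially.

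For a regular quadruple, the $p$-part of $\Z^2/\Lambda$ is $\mathbf F_p$, and $(1,0)$, $(0,1)$, $(a,a)$ have non-zero images in it. Let $y_p$ be the image of $y$. Then $\kappa=\kappa_p\kappa'$, where $\kappa'$ depends only on the prime-to-$p$ part of $y$ and $|\kappa'|\le|h|$. For some $b\ne0$ in $\mathbf F_p$, we have $\kappa_p(y)=e(b\overline{y_p}/p)$ if $y_p\ne0$, and $\kappa_p(y)=0$ otherwise.

Let $\nu\ge\mathbf 1_{[-1,1]}$ be a Schwartz function with spectrum in $[-\frac1{10},\frac1{10}]$. By taking a trace, the fourth power of the operator norm of $(\kappa(j,j'))_{|j|,|j'|\le U}$ is at most
\begin{multline*}
\sum_{k,k'}\sum_{j,j'}\nu\bigl(\tfrac jU\bigr)\nu\bigl(\tfrac{j+k}U\bigr)\nu\bigl(\tfrac{j'}U\bigr)\nu\bigl(\tfrac{j'+k'}U\bigr)\\
\times\kappa(j,j')\bar\kappa(j+k,j')\bar\kappa(j,j'+k')\kappa(j+k,j'+k').
\end{multline*}
Every non-zero vector of the lattice dual to $\Lambda$ has a coordinate of size at least $1/(2U)$. So by Poisson summation, the inner sum is exactly the integral of the weights times the mean of the product over $\Z^2/\Lambda$.

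If $p\nmid kk'$, the $p$-part of this product is an additive character evaluated at a rational function of $y_p$, with at most four simple poles and a pole at $0$. By Weil's bound, the mean is $O(h^4p^{-1/2})$. So the operator norm is $\ll|h|U(p^{-1/2}+U^{-1})^{1/4}$. Summing over $h$ and over the regular quadruples completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop II}}

Put $H=P$ if $n=3$, and $H=X^{-1/100}$ if $n\ge4$. Let $R\ge1$ be the least number such that
\[U_1=UR^{-1+1/n},\qquad V_1=VR^{-1/n}\]
satisfy $U_1^2\le HV_1$. Explicitly, $R=\max(1,U^2/(HV))^{n/(2n-3)}$. The hypotheses on $U$ give
\[R\le U,\qquad U_1\ge X^{1/10},\qquad V_1/U_1\ge X^{1/10},\qquad V_1/U_1^{n-1}\le P^{-1}.\]
Put $Y=X/(RP)$ and $T=P^{c'}$, where $c'=c'(n)>0$ is small.

\emph{Widening the arcs.} The difference $\KK_{X/P}-\KK_Y$ involves only $q\le P$ and $P/X\le|z|\le2RP/X$. In this range, the bracket in Lemma~\ref{lem major} is $\ll X/Q+\LL^{O(1)}V$. So the difference contributes
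\[\ll X^{n-1}\bigl(|a|\LL P^{-1/2}+\LL^{O(1)}U^{1-n/2}\bigr).\]
In the same way, $\MM_Y(u\cdot v)$ has operator norm $O(|a|\LL X^{n/2-1})$.

\emph{Removing bad directions.} Call $u$ \emph{bad} if there is a non-zero $m\in\Z^n$, with $|m|\le R^{1-1/n}/T$, within distance $R^{-1/n}/T$ of $\R u$. Such a $u$ lies in a cylinder about $\R m$ of radius $UR^{-1/n}/(T|m|)$, and this radius is at least $1$. Summing volumes over $m$ shows that there are $O(U^nT^{-n})$ bad vectors.

For each $u$, the equation $u\cdot v=a$ has $O(|a|V^{n-1}/U)$ solutions $v$. Together with the bound for $\MM_Y$, this shows that the bad vectors contribute $O(|a|\LL X^{n-1}T^{-n/2})$.

\emph{Rescaling.} Partition the remaining $u$ into $O(R^{n-1})$ cells, in each of which the unit vectors $u/|u|$ are within $1/R$ of one another. Fix a cell, and let $u_0$ be one of its unit vectors.

If $|u_0\cdot v|>4V/R$, then $|u\cdot v|\ge\frac14U|u_0\cdot v|\gg PY$ throughout the cell. For $|b|\gg PY$ we have $\KK_Y(b)\ll P^2Y^4|b|^{-5}$. So these $v$ contribute $O(X^{n-1}P^{-2})$ over all the cells. For each cell, $O(V_1^n)$ vectors $v$ remain.

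Let $\mathsf A\in SL_n(\R)$ scale by $R^{-1+1/n}$ along $u_0$, and by $R^{1/n}$ on its orthogonal complement. Then $|\mathsf Au|\ll U_1$ and $|{}^t\!\mathsf A^{-1}v|\ll V_1$. Since the cell contains no bad vector, non-zero vectors of $\mathsf A\Z^n$ have length at least $1/T$. A reduced basis of this lattice gives a factorization $\mathsf A=\mathsf B\mathsf g$, with $\mathsf g\in GL_n(\Z)$ and $\|\mathsf B^{\pm1}\|\ll T^{n-1}$. Hence
\[|\mathsf gu|\le T^nU_1,\qquad|{}^t\mathsf g^{-1}v|\le T^nV_1,\qquad\mathsf gu\cdot{}^t\mathsf g^{-1}v=u\cdot v.\]
Apply Cauchy's inequality in $v$, and then Lemma~\ref{lem unbalanced} with $T^nU_1$ and $T^nV_1$ in place of $U$ and $V$. Since $RU_1V_1\asymp X$, the sum over all cells is
\[\ll T^{O(1)}|a|\LL X^{n-1}\bigl((V_1/U_1^{n-1})^{1/2}+P^{-1/8}\bigr).\]
The exponent of $T$ depends only on $n$, so a small $c'$ proves the proposition. \qed

\section{Proof of Proposition~\ref{prop main}}\label{sec proof}

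Let $P=\LL^C$, with $C$ large in terms of $B$. Write $\KK=\KK_{X/P}$ and $x=X^n$. For a function $f$ on ideals, put
\[\Sigma(f)=\sum_{\alpha\in\OO}f(\alpha)W(\alpha/X)\KK(\ell(\alpha)).\]
Only $\alpha$ with $\eta x\le|N\alpha|\ll x$ occur. We call a quantity \emph{negligible} if it is $O(X^{n-1}\LL^{-B})$.

\subsection{Linear and bilinear sums}

By \eqref{eq gen}, the elements of $\dd$ are the products $u_\dd v$ with $v\in\mathfrak c^{-1}$. Identify $\mathfrak c^{-1}$ with $\Z^n$ through a basis $(e_i)$, and attach to $\dd$ the vector $u=(\ell(u_\dd e_i))_i\in\Z^n$. For fixed $\mathfrak c$, the vector $u$ determines $\dd$. Moreover $|u|\asymp N\dd^{1/n}$, $|v|\ll X/|u|$ and $\ell(u_\dd v)=u\cdot v$.

\emph{Type II.} Let $f_1,f_2$ be bounded. Suppose both are supported on norms at least $x^{1/3}P^4$ if $n=3$, or at least $x^{3/10}$ if $n\ge4$. Then $\LL\,\Sigma(f_1*f_2)$ is negligible. Indeed, split both norms dyadically and take for $\dd$ the factor in the smaller range. Separate the variables in $W$ by Fourier inversion on $G$. This costs a power of $\LL$ independent of $C$, and Proposition~\ref{prop II} applies.

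\emph{Type I.} Let $f_1$ be bounded and supported on norms at most $x^{0.34}$. Then $\Sigma(f_1*1)$ is negligible. Indeed, let $|u|\asymp U$ and $V=X/U$. By Poisson summation, the sum over $v$ is
\[\ll\eta^{-O(1)}V^n\int_0^1\mm(t)\sum_{m\in\Z^n}(1+V|tu-m|)^{-n-10}\,dt .\]
If $m\notin\R u$, then $V|tu-m|\gg V/U\ge X^{0.3}$, so these terms are negligible. The other terms correspond to reduced fractions $r/q$ modulo $1$ with $q\mid u$. Each contributes $O(1/X)$ to the integral, and $O(P^{-9}/X)$ if $q\le P$. Since $O((U/q)^n)$ of the vectors $u$ are divisible by $q$, each dyadic range contributes $O(\eta^{-O(1)}X^{n-1}/P)$.

\subsection{Detecting primes}

We use Harman's sieve \cite{Har}. As in \cite{DFI,HB}, products of three nearly equal primes need separate treatment.

Let $\rho$ be the indicator of the ideals with no prime factor of norm at most $x^{3/10}$, and put $D=2x^{1/3}P^4$. Write $\rho\pr=s_0+l$, using a smooth partition of unity in the norm, with $s_0$ supported on norms at most $D$ and $l$ on norms at least $D/2$. On squarefree ideals in our range,
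\begin{equation}\label{eq identity}
\pr=(\rho-s_0*\rho)-\tfrac12\,l*l+\tfrac12\,l*s_0*s_0+\tfrac13\,s_0*s_0*s_0 .
\end{equation}
To check this, note that an ideal in the support of $\rho$ has at most three prime factors $\pp_i$. With one factor, both sides are $1$. With two, both are $0$, since $s_0$ vanishes on the larger factor. With three, the right side is $\prod_i(1-s_0(\pp_i))$, which is $0$ since $s_0=1$ on the smallest factor.

The elements of $\pp^2$ are $\gg N\pp^{2/n}$ apart. So on any hyperplane, the number of our $\alpha$ at which \eqref{eq identity} fails is
\[\ll X^{n-1}\sum_{N\pp>x^{3/10}}N\pp^{-4/3}\ll X^{n-1}x^{-1/10}.\]
Since $\sum_b|\KK(b)|\ll P^2$, their contribution is negligible.

The second and third terms of \eqref{eq identity} are of Type II. If $n\ge4$, so is the last, and we put $E=0$. If $n=3$, all three primes in the last term have norm $X\LL^{O(1)}$ on the support of $W$. We cut $s_0$ off smoothly below that range to obtain $s$, and put $E=\frac13s*s*s$.

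For the first term, write $\rho-s_0*\rho=f_0*1$, where $|f_0|\le1$. The part of $f_0$ on norms at most $D$ gives a Type I sum. Order the prime ideals by norm, breaking ties arbitrarily. If $f_0(\dd)\ne0$ and $N\dd>D$, write $\dd=\dd_1\dd_2$, where $\dd_1$ is the shortest product of the largest prime factors of $\dd$ whose norm exceeds $D$. Then $D<N\dd_1\le Dx^{3/10}$ and $f_0(\dd)=f_0(\dd_1)\mu(\dd_2)$.

Summing over $\dd_2$ gives the condition that no prime factor of $(\alpha)/\dd_1$ precedes the least prime factor of $\dd_1$. This is an inequality between two integers of size $O(x)$, which Fourier series separate at a cost of $O(\LL)$. What remains is of Type II. We conclude that $\Sigma(\pr-E)$ is negligible.

\subsection{Products of three primes}

We prove \eqref{eq sieve}. Each $\alpha$ counted there is divisible by a prime $\pp$ in the support of $s$, and $N\alpha$ has no prime factor below $X^{3/10}$. By the spacing argument above, the primes $\pp$ of degree greater than one contribute $O(X^{1.9})$.

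If $\pp$ has degree one, then $\ell(\pp)=\Z$. So the $\alpha\in\pp$ with $\ell(\alpha)=a$ form a coset of a plane lattice of covolume $\asymp N\pp$. A shortest vector $m$ of this lattice satisfies $N\pp^{1/3}\ll\|m\|\ll N\pp^{1/2}$. Our $\alpha$ therefore lie on $O(X\|m\|/N\pp)$ progressions $\alpha_0+tm$, with $t\ll X/\|m\|$.

Since $\ell(\alpha_0)\ne0=\ell(m)$, the quotient $\alpha_0/m$ is irrational, so it generates $K$. Thus $N(\alpha_0+tm)$ has as many roots modulo $p$ as there are ideals of norm $p$, except when $p$ divides a certain non-zero integer of size $X^{O(1)}$. By the upper bound sieve \cite[Chap.~6]{IK}, each progression contributes $O(X\|m\|^{-1}\LL_2^3/\LL)$. Since $\sum_\pp s(\pp)/N\pp\ll\LL_2/\LL$, we obtain \eqref{eq sieve}.

\subsection{The main term}

Put $f=\pr-E$ and $k_0(b)=\int\varphi(Xz/P)e(zb)\,dz$. Up to a negligible error, the left side of \eqref{eq main} now equals
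\[\sum_{q\le P}\sum_\alpha f(\alpha)W(\alpha/X)k_0(\ell(\alpha)-a)c_q(\ell(\alpha)-a).\]
All these $\alpha$ are prime to $q$. Expand $c_q(\ell(\alpha)-a)$ in characters of $(\OO/q)^\times$. By \eqref{eq Poisson} and (M1), each non-trivial character contributes $O(X^n\LL^{-J})$ for any $J$. The trivial character has coefficient $g(q)c_q(a)$, and $\sum_{q\le P}g(q)c_q(a)=\SSS(a)+O(|a|/P)$. Replacing $k_0(\ell(\alpha)-a)$ by $k_0(\ell(\alpha))$ makes a negligible change. This proves \eqref{eq main} with
\[\mathcal N=\sum_\alpha f(\alpha)W(\alpha/X)k_0(\ell(\alpha)),\]
which does not depend on $a$.

By \eqref{eq sieve}, and a trivial bound on the hyperplane $\ell=0$, the function $E$ contributes $O(X^{n-1}\LL^{-3/2})$ to $\mathcal N$. By (M2) applied to small cubes, $\pr$ contributes
\[\frac1{r_K}\int_{K_\R}\frac{W(y/X)k_0(\ell(y))}{\log|Ny|}\,dy\]
up to a negligible error. Here $\log|Ny|=n\LL+O(\LL_2)$, $\int k_0=1$ and $\int|bk_0(b)|\,db\ll X/P$. With Lemma~\ref{lem smooth}, this gives the stated value of $\mathcal N$. \qed

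\end{document}
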